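\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lm}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[trm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\eps{\varepsilon}
\def\B{\mathsf{B}}
\def\I{\mathsf{I}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\R{\mathcal{R}}
\def\U{\mathcal{U}}
\def\ex{\mathsf{e}}

\title{Asymptotics for primes in shifted product sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We obtain an asymptotic formula for
$$\sum_{m\le M}\sum_{n\le N}\alpha(m)\beta(n)\Lambda(mn+h),$$
where $h\neq0$ is fixed, $\log M\asymp\log N$, and $\alpha,\beta$ are arbitrary bounded sequences. It counts the primes $ab+1$ with $a$ and $b$ taken from any two dense sets, and shows that congruences to small moduli are the only obstruction to their existence. In particular, every finite colouring of the integers admits many monochromatic pairs $a,b$ with $ab+1$ prime.

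The main new ingredient is a transference theorem. For a function bounded by a pseudorandom majorant, it deduces cancellation in bilinear sums with two long variables from cancellation in sums where one variable has polylogarithmic size.
\end{abstract}
\maketitle

\section{Introduction}
S\'ark\"ozy and Stewart \cite{SS} asked what can be said about the prime factors of $ab+1$ when $a$ and $b$ range over dense sets of integers. Matom\"aki \cite{Mat} established the following.
\begin{trm}
Let $\delta>0$, let $N$ be large, and let $A,B\subset\{1,\ldots,N\}$ have at least $\delta N$ elements each. Then some $ab+1$ with $a\in A$ and $b\in B$ has a prime factor of size at least $N^{1+\delta/9}$.
\end{trm}
S\'ark\"ozy and Stewart conjectured a prime factor of size $\gg_\delta N^2$. One expects even more: unless congruences prevent it, $ab+1$ should itself be prime with the usual frequency. For the sums $a+b$, the corresponding statement follows from the circle method. For products it runs into the parity problem, since $A$ and $B$ may be level sets of the Liouville function.

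The parity barrier for shifted primes was broken very recently. Two preprints of OpenAI \cite{WD,PD} produce smooth shifted primes and prove the Poisson--Dirichlet law for $p-1$. L\"u, Wang and Wu \cite{LWW} then showed that $\sum_{p\le x}\mu(p+2)=o(\pi(x))$; see also \cite{HLWW,TP}. As far as we know, the weight placed on the shifted prime in this line of work always behaves in a prescribed way under multiplication by small primes. The representation function of an arbitrary product set comes with no such property.

In this paper we prove the expected asymptotic for arbitrary dense sets (Theorem \ref{main}).

\subsection{Preliminaries}
We fix an integer $h\ne0$ and a real number $0<c\le1/2$, on which implied constants may depend. The asymptotic parameter is $x$, and $L=\log x$. The letter $p$ denotes a prime, $\tau$ is the divisor function, and $\ex(\theta)=\exp(2\pi i\theta)$. Averages are denoted by $\E$. A function is \emph{$1$-bounded} if its modulus is at most $1$.

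An integer is \emph{$y$-smooth} if it has no prime factor above $y$, and \emph{$y$-rough} if it has none up to $y$. We write $\rho_y$ for the indicator function of the $y$-rough integers, and put
$$V(z)=\prod_{p\le z}\Big(1-\frac1p\Big),\qquad \nu_{w,z}(t)=\prod_{w<p\le z}\frac p{p-1}1_{p\nmid t},\qquad \nu_z=\nu_{1,z}=\frac{\rho_z}{V(z)}.$$

We use freely the fundamental lemma of sieve theory, the Siegel--Walfisz theorem, the large sieve, Weil's bound and the mean value theorems for Dirichlet polynomials, all of which are in \cite{IK}. We also need two further standard estimates. The first is the Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK}: for a $1$-spaced set $\mathcal S\subset[-T,T]$,
\begin{equation}\label{HM}
\sum_{t\in\mathcal S}\Big|\sum_{m\le M}a_mm^{it}\Big|^2\ll(M+|\mathcal S|\sqrt T)\log(2T)\sum_m|a_m|^2.
\end{equation}
The second follows from the Vinogradov--Korobov zero-free region for Dirichlet $L$-functions \cite[Chapter 9]{Mon}. For all $\eta,A>0$ there is $A'$ such that
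\begin{equation}\label{VK}
\sum_{p\in I,\ p\equiv b\bmod q}p^{it}\ll NL^{-A}
\end{equation}
whenever $x^\eta/2\le N\le x$, $I\subset(N,2N]$ is an interval, $q\le L^A$ and $L^{A'}\le|t|\le x^2$.

\subsection{The main theorem}
\begin{trm}\label{main}
Fix $w\ge2|h|$. Let $x=MN$ with $M,N\ge x^c$. Then, uniformly for $1$-bounded sequences $\alpha$ and $\beta$,
$$\sum_{m\le M}\sum_{n\le N}\alpha(m)\beta(n)\Lambda(mn+h)=\sum_{m\le M}\sum_{n\le N}\alpha(m)\beta(n)\nu_w(mn+h)+O(w^{-1/4}x)+o(x).$$
\end{trm}
The main term depends only on the distribution of $\alpha$ and $\beta$ modulo $\prod_{p\le w}p$. The term $o(x)$ is ineffective. It is too weak for coefficients supported on the primes, so the theorem says nothing about twin primes.

\subsection{Primes of the form $ab+1$}
When one of the two sets is well distributed, the main term becomes explicit.
\begin{cor}
Let $A\subset\N$ have relative density $\delta$ in every infinite arithmetic progression. Then, uniformly for $B\subset\{1,\ldots,N\}$,
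$$\#\{(a,b)\in A\times B: a\le N,\ ab+1\text{ is prime}\}=\frac{\delta N}{2\log N}\sum_{b\in B}\frac b{\phi(b)}+o\Big(\frac{N^2}{\log N}\Big).$$
\end{cor}
\begin{proof}[Proof assuming Theorem \ref{main}]
Uniformly in $b$, the sum of $\nu_w(ab+1)$ over $a\in A\cap[1,N]$ is $(\delta+o(1))N\prod_{p\mid b,\,p\le w}p/(p-1)$. This product differs from $b/\phi(b)$ by $O(1/w)$ on average over $b\le N$. Let $w$ tend to infinity slowly. Proper prime powers and pairs with $ab\le N^2/\log^2N$ are negligible, and for the other pairs $\log(ab+1)\sim2\log N$.
\end{proof}
The next application needs no local hypothesis.
\begin{cor}
If $\N$ is coloured with $k$ colours and $N$ is large, then there are $\gg_kN^2/\log N$ monochromatic pairs $a,b\le N$ such that $ab+1$ is prime.
\end{cor}
\begin{proof}[Proof assuming Theorem \ref{main}]
Let $w=Ck^8$ with $C$ large, and let $W=\prod_{p\le w}p$. Let $A$ be the largest colour class among the multiples of $W$ up to $N$. For any fixed $w'\ge w$, Lemma \ref{pseudo} gives
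$$\sum_{a,b\in A}\nu_{w'}(ab+1)\ge\sum_{a,b\in A}\nu_{w,w'}(ab+1)\ge\frac{N^2}{W^2}\big(k^{-2}-O(w^{-1/4})-o(1)\big)\ge\frac{N^2}{2k^2W^2}.$$
Apply Theorem \ref{main} with $w'$ in place of $w$, taking $w'$ large in terms of $k$.
\end{proof}

\subsection{Overview of the general strategy}
In Section \ref{sec:main} we subtract from $\Lambda$ some terms that sieve methods can handle. The remainder $f$ is a combination of convolutions and is dominated by two sieve weights of different levels. As in \cite{GT,Bie}, we average these weights to get a single pseudorandom majorant.

Section \ref{sec:transfer} contains the main new argument. The number $f(mn+h)$ does not change when small prime factors move between $m$ and $n$, so we may average $\alpha(m)\beta(n)$ over such moves. At a suitable scale, the average is almost symmetric under exchanging a factor $d$ of $m$ with a factor of $n$. We show that it then depends on $d$ only through a bounded partition. This reduces the problem to sums in which $d$ has polylogarithmic size. The criterion of K\'atai \cite{Kat} makes a reduction of this kind when the weight is multiplicative.

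Section \ref{sec:typeII} estimates these sums. The passage to a determinant equation, and the use of high traces on a graph whose vertices carry lists of primes, come from \cite{PD,WD}; the trace method for such graphs goes back to \cite{HR,Pil}. We need arbitrary coefficients, which may moreover depend on a divisor of the long variable, so we give a complete proof. The appendices contain the pseudorandomness of the majorant and a lemma on divisors.

\section{Proof of Theorem \ref{main}}\label{sec:main}
For a function $g$ on $\Z$, let
$$\|g\|=\frac1x\sup_{\alpha,\beta}\Big|\sum_{m\le M}\sum_{n\le N}\alpha(m)\beta(n)g(mn+h)\Big|,$$
the supremum being over $1$-bounded sequences. Let $\eps$ be the reciprocal of a large fixed integer, and put
\begin{equation}\label{params}
\eta=\frac c{400\log(1/\eps)},\quad w_0=\eps^{-8},\quad z_0=\exp(\sqrt L),\quad z_1=x^\eta,\quad z_2=x^{1/2-\eta}.
\end{equation}
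Split $m$ and $n$ into classes modulo $\prod_{p\le w}p$. The function $\nu_w(mn+h)$ is constant on each pair of classes and has mean $O(1)$. Lemma \ref{pseudo}, applied with $w$ and then with $w_0$, therefore gives
\begin{equation}\label{models}
\|\nu_{z_0}-\nu_w\|\ll w^{-1/4}+o(1),\qquad \|\nu_{z_1}-\nu_{z_0}\|\ll\eps.
\end{equation}
As $\eta$ is arbitrarily small, it suffices to show that $\|\Lambda-\nu_{z_0}\|\ll\eta$ for large $x$.

Every function whose norm we estimate below is $O_\eps(L)$. We may therefore assume that $m>M/L^2$ and $n>N/L^2$, so that $t=mn+h$ lies in $(x/L^5,2x]$. We may also ignore the $t$ that are proper prime powers or are divisible by the square of a prime above $z_1$.

\subsection{Decomposition of the von Mangoldt function}
We first check that
\begin{equation}\label{rough}
\|\Lambda-L\rho_{z_2}\|\ll\eta.
\end{equation}
For $q\le x$ coprime to $h$, Weil's bound shows that the number of pairs $m\le M$, $n\le N$ with $q\mid mn+h$ is
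$$x\phi(q)q^{-2}+O\big(x^{o(1)}(q^{1/2}+(M+N)/q)\big).$$
An upper bound sieve of level $x^{1/50}$ then shows that $t$ is prime for $O(x/L)$ pairs. It also shows that $t$ is a product of two primes above $z_2$ for $\ll\sum_{z_2<p\le\sqrt{2x}}x/(pL)\ll\eta x/L$ pairs. Since $\log t\sim L$, this proves \eqref{rough}.

Let $\mathcal P$ be the set of primes in $(z_1,z_2]$, and let $\delta_0=\exp(-L^{1/10})$. Define
$$\theta_0(m)=\frac{\rho_{z_1}(m)}{1+\#\{p\in\mathcal P:p\mid m\}},\qquad \theta(\xi)=\frac1{\delta_0\xi}\sum_{\xi<m\le(1+\delta_0)\xi}\theta_0(m),\qquad a=\theta_0-\nu_{z_0}\theta.$$
Ramar\'e's identity reads $\rho_{z_1}(t)-\rho_{z_2}(t)=\sum_{p\in\mathcal P,\,p\mid t}\theta_0(t/p)$. For arguments above $\sqrt x$ we have $\theta\ll1/(\eta L)$, and hence $|a|\le2$. Moreover, for every $A$,
\begin{equation}\label{SW}
\sum_{\substack{\xi<m\le\xi'\\ m\equiv b\bmod q}}a(m)\ll_{A,\eta}\xi L^{-A}\qquad(\sqrt x\le\xi\le\xi'\le2\xi\le2x,\quad q\le L^A).
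\end{equation}
Indeed, the sum vanishes unless $(b,q)=1$. On squarefree integers, $\theta_0$ is a combination of $O_\eta(1)$ convolutions of indicator functions of primes in intervals above $z_1$. By Siegel--Walfisz it is equidistributed in the reduced classes. By the fundamental lemma and partial summation, $\nu_{z_0}\theta$ contributes $\phi(q)^{-1}\int_\xi^{\xi'}\theta+O(\xi L^{-A})$, and this integral is $\sum_{\xi<m\le\xi'}\theta_0(m)+O(\delta_0\xi)$.

Summing over the powers of two $M',N'$ with $x/L^6\le M'N'\le2x$, we set
\begin{equation}\label{deff}
f=L\sum_{M',N'}\big(a1_{(M',2M']}\big)*1_{\mathcal P\cap(N',2N']}.
\end{equation}
For the $t$ under consideration, we get
$$L\rho_{z_2}=LV(z_1)\nu_{z_1}-f-g-L\Theta\nu_{z_0},$$
where
$$\Theta(t)=\sum_{p\in\mathcal P}\frac{\theta(t/p)}p,\qquad g(t)=L\nu_{z_0}(t)\sum_{p\in\mathcal P}\theta(t/p)\Big(1_{p\mid t}-\frac1p\Big).$$

\subsection{Analysis of the main term}
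Up to a negligible error, $\Theta(t)$ is the mean of $\rho_{z_1}-\rho_{z_2}$ on $(t,(1+\delta_0)t]$. The fundamental lemma and the prime number theorem give $L\Theta=LV(z_1)-1+O(\eta)$. Since $LV(z_1)\ll1/\eta$, it follows from \eqref{models} and \eqref{rough} that
\begin{equation}\label{almost}
\|\Lambda-\nu_{z_0}\|\ll\eta+\|f\|+\|g\|.
\end{equation}

We claim that $\|g\|=o(1)$. Only the $m$ coprime to $h$ contribute. For these, the fundamental lemma lets us replace $\rho_{z_0}$ by an upper bound sieve of level $\exp(L^{3/4})$. We split $m$ and $n$ into classes to each modulus of this sieve, and into intervals of relative length $\delta_0^2$, on which $\theta(t/p)$ is constant up to $O(\delta_0)$. There are $x^{o(1)}$ pieces. On each of them, for $z_1\le P\le z_2$, Dirichlet characters and the large sieve give
$$\sum_{P<p\le2P}\Big|\sum_{m,n}\alpha(m)\beta(n)\Big(1_{p\mid mn+h}-\frac1p\Big)\Big|\ll\frac{\big((P^2+M)(P^2+N)x\big)^{1/2}}P\ll x^{1-\eta}.$$
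This proves the claim.

\subsection{Reduction of the main theorem}
Our majorant is
$$\nu=\tfrac12(\nu_{w_0,z_0}+\nu_{w_0,z_1}).$$
From \eqref{deff} we have $|f|\ll\eta^{-2}(\nu_{z_0}+\nu_{z_1})\ll\eta^{-3}\nu$. We now describe the other property of $f$ that we use.

\begin{dfn}\label{config}
Let $K,C_0,C\ge2$ be constants. A \emph{configuration} consists of numbers $y,Y,P_0,\ldots,P_K$ such that, with $E=\prod_{l=1}^K2P_l$,
$$L^{110}\le y\le\min(Y,P_1),\qquad 2P_l\le P_{l+1}\quad(1\le l<K),\qquad(LYE)^{C_0}\le P_0\le L^C.$$
Let $\R$ be the set of $y$-smooth integers in $[1,Y]$. Let $\mathcal D$ be the set of products $p_0\cdots p_K$ with $p_l\in(P_l,2P_l]$, and put $D=P_0\cdots P_K$. For a $1$-bounded function $\gamma$, write
$$T(f)=\sum_{r\in\R}\ \sum_{\ell\ge1,\ r\mid\ell}\Big|\sum_{d\in\mathcal D}\gamma(d,r)f(d\ell+h)\Big|^2.$$
A function $f$, depending on $x$, is \emph{dilation-uniform} if there exist $K$ and $C_0$ such that, for every $C$, we have $T(f)\ll xDL^{-40}$ uniformly in the configuration and in $\gamma$.
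\end{dfn}

\begin{trm}\label{transfer}
If $f$ is dilation-uniform and $|f|\le\nu$, then $\|f\|\ll\eps^{1/2}$ for large $x$. The implied constant depends only on $h$ and $c$.
\end{trm}

\begin{prop}\label{typeII}
Let $K=4000$ and let $C_0$ be large in terms of $\eta$. Let $X=M'N'\in[x/L^6,2x]$ with $x^\eta/2\le N'\le x^{1/2-\eta}$. Let $a$ be a real sequence supported on $(M',2M']$, bounded by $2$ and satisfying \eqref{SW}. Let $\mathcal Q$ be the set of primes in a subinterval of $(N',2N']$. Then, for every $C$, uniformly in the configuration and in $\gamma$,
$$T(a*1_{\mathcal Q})\ll XDL^{-50}.$$
\end{prop}

The sum \eqref{deff} has $O(L\log L)$ nonzero terms, so $f$ is dilation-uniform by Proposition \ref{typeII}. Theorem \ref{transfer} gives $\|f\|\ll\eta^{-3}\eps^{1/2}\ll\eta$. By \eqref{almost}, this proves Theorem \ref{main}.

\section{Proof of Theorem \ref{transfer}}\label{sec:transfer}
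Extend $\alpha$ and $\beta$ by zero. Put $G=(K+1)\eps^{-2}$ and choose exponents
$$2\le a_1<b_1<a_2<\dots<a_K<b_K<a_0<b_0$$
with $\log(b_l/a_l)\ge2G$ for all $l$, and $a_0\ge2C_0(Kb_K+10/\eps)$. Let $\kappa=\max(2b_0,110)$. Finally, let $\delta>0$ be small in terms of all these constants.

\subsection{Averaging over factorisations}
Let $\varpi(\xi)=\min(1,\xi^{-2})$. We equip $\N^2$ with the measure
$$\mu(m,n)=x^{-1}\varpi(m/M)\varpi(n/N),$$
of total mass at most $4$. Given $y$, write $m=um_1$ and $n=vn_1$, where $u,v$ are $y$-smooth and $m_1,n_1$ are $y$-rough, and put $r=uv$. Let $F_y(r,m_1,n_1)$ be the conditional expectation of $\alpha(m)\beta(n)$ given $(r,m_1,n_1)$. The quantity we have to bound is
\begin{equation}\label{target}
\int F_y(r,m_1,n_1)f(rm_1n_1+h)\,d\mu.
\end{equation}
The $\sigma$-algebras involved decrease as $y$ grows. By Pythagoras' theorem, there is thus some $y=L^{\kappa^j}$ with $1\le j\ll1/\delta$ such that
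\begin{equation}\label{stable}
\int|F_y-F_{y^\kappa}|^2\,d\mu\le\delta.
\end{equation}
We fix this $y$ and put $Y=y^{1/\eps}$.

Let $\I_i$ be the set of $y$-rough integers in $(e^{\eps i},e^{\eps(i+1)}]$. The \emph{box} $\B=(r,i,j)$ is the set of pairs $(m,n)$ with $uv=r$, $m_1\in\I_i$ and $n_1\in\I_j$. Put
$$Z_\B=\sum_{uv=r}\varpi(ue^{\eps i}/M)\varpi(ve^{\eps j}/N),\qquad F_\B(m_1,n_1)=\sum_{uv=r}c_v\,\alpha(um_1)\beta(vn_1),$$
where $c_v$ is the summand of $Z_\B$ indexed by $v$, divided by $Z_\B$. Thus $F_\B$ is a convex combination of products. Suppose that $m_1$ and $n_1$ are within a factor $1+O(\eps)$ of $e^{\eps i}$ and $e^{\eps j}$. Since $\log\varpi$ is Lipschitz in $\log\xi$, the fibre over $(r,m_1,n_1)$ has measure $(1+O(\eps))Z_\B/x$, and
\begin{equation}\label{FB}
F_y(r,m_1,n_1)=F_\B(m_1,n_1)+O(\eps).
\end{equation}

\subsection{Elimination of a negligible set}
A box is \emph{admissible} if
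$$r\le Y,\qquad e^{\eps i}\le M,\qquad e^{\eps j}\le N,\qquad \eps^2x/2\le re^{\eps(i+j)}\le x.$$
For each $r$, this leaves $O_\eps(1)$ values of $i+j$ and confines $\eps i$ to an interval of length $2\log Y$. An admissible box satisfies
\begin{equation}\label{mass}
\mu(\B)\asymp Z_\B|\I_i||\I_j|/x\asymp_\eps Z_\B/(r\log^2y).
\end{equation}
It is \emph{regular} if moreover
$$\sum_{p\mid r,\ p>w_0}\frac1p\le\eps^4\qquad\text{and}\qquad C_1^{-1}\le\frac{Z_\B\log y}{\tau(r)}\le C_1.$$
Let $S_\B$ be the set of integers $s$ for which $(r,i+s,j-s)$ is regular. A regular box is \emph{typical} if $|S_\B|\ge c_1\log y$.

\begin{lm}
For suitable $C_1,c_1>0$ depending only on $\eps$, the boxes that are not typical contribute $O(\eps^{1/2})$ to \eqref{target}.
\end{lm}
\begin{proof}
Outside the admissible boxes, $F_y$ vanishes unless $u>\sqrt Y$, $v>\sqrt Y$, $m\le\eps M$ or $n\le\eps N$. Each of these conditions involves a single variable and has measure $O(\eps)$, because $\log u$ and $\log v$ have mean $O(\log y)$. Using \eqref{upper} in the other variable, then Cauchy--Schwarz, we see that they contribute $O(\eps^{1/2})$.

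By \eqref{upper}, the mean of $\nu(mn+h)$ on an admissible box is $O(r/\phi(r))$, and $r/\phi(r)$ is bounded in $L^2(\mu)$. So it suffices to show that the admissible boxes which are not typical have measure $O(\eps)$. The first condition of regularity fails with measure $O(\eps^{-4}/w_0)=O(\eps^4)$, by Markov's inequality.

For the other conditions we use \eqref{mass} and $\sum_{r\in\R}\tau(r)/r\ll\log^2y$. The boxes with $Z_\B\log y<\tau(r)/C_1$ have measure $O_\eps(1/C_1)$. Next, each summand of $Z_\B$ is $\ll_\eps\min(\xi^2,\xi^{-2})$, where $\xi=ue^{\eps i}/M$. Summing over the admissible boxes with a given $r$, we get $\sum Z_\B\ll_\eps\tau(r)$ and
$$\sum Z_\B^2\ll_\eps\#\{(u,u'):u\mid r,\ u'\mid r,\ |\log(u/u')|\le1\}\ll\int_{-1}^1\Big|\sum_{u\mid r}u^{it}\Big|^2dt.$$
By Lemma \ref{divisors}, after discarding a set of $r$ whose boxes have measure at most $\eps$, the integral is $O_\eps(\tau(r)^2/\log y)$. The remaining boxes with $Z_\B\log y>C_1\tau(r)$ then have measure $O_\eps(1/C_1)$. Finally, the regular boxes that are not typical have measure $O_\eps(C_1c_1)$. We choose $C_1$ large and then $c_1$ small.
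\end{proof}

\subsection{Extraction of a small factor}
Let $d=p_0\cdots p_K$ be random, where the primes $p_l\in(y^{a_l},y^{b_l}]$ are independent and have probabilities proportional to $1/p_l$. The \emph{cell} of $d$ is specified by the dyadic interval containing each $p_l$, together with the integer $t$ for which $d\in J_t:=(e^{\eps^2t},e^{\eps^2(t+1)}]$. By our choice of exponents, each cell is contained in the set $\mathcal D$ of a configuration. Let $\I_{i,t}$ be the set of $y$-rough integers in $e^{-\eps^2t}(e^{\eps i},e^{\eps(i+1)}]$.

Let $i$ be one of the two indices of an admissible box. By the fundamental lemma, any bounded number of the events $p\mid m$, with $y<p\le y^\kappa$, behave on $\I_i$ like independent events of probability $1/p$. The relative error is smaller than any fixed negative power of $L$. Hence the following hold for $1$-bounded $g$:
\begin{gather}
\E_{m\in\I_i}k1_{k\mid m}g(m)=\E_{m\in\I_{i,t}}g(km)+O(\eps)\qquad(k\in J_t\ \ y\text{-rough},\ k\le y^\kappa),\label{TK0}\\
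\E_{m\in\I_i}g(m)=\E_d\E_{m\in\I_{i,t}}g(dm)+O(\eps),\label{TK1}\\
\sum_{y<p\le y^\kappa}\frac1p\big|\E_{m\in\I_i}(p1_{p\mid m}-1)g(m)\big|^2\ll1.\label{TK2}
\end{gather}
The first compares two intervals whose symmetric difference has relative size $O(\eps)$. The second holds because $\E_dd1_{d\mid m}$ differs from $1$ by $O((K+1)/G)$ in mean square. The third is Bessel's inequality.

By \eqref{upper}, the function $\E_{n_1\in\I_j}\nu(rm_1n_1+h)$ of $m_1$ is bounded when $\B$ is regular. Therefore, up to $O(\eps^{1/2})$, the integral \eqref{target} equals
\begin{equation}\label{marked}
\sum_{\B\text{ typical}}\mu(\B)\,\E_d\E_{m_2\in\I_{i,t}}\E_{n_1\in\I_j}F_\B(dm_2,n_1)f(drm_2n_1+h).
\end{equation}

\subsection{Exchange of two factors}
Given a typical box $\B$ and $d\in J_t$, choose $s\in S_\B$ uniformly at random. Put $t'=t+s/\eps$ and $\B'=(r,i+s,j-s)$. Choose a prime $q\in J_{t'}$ with probability proportional to $1/q$, and choose $m_2\in\I_{i,t}$ and $n_2\in\I_{j,t'}$ uniformly. Both $d$ and $q$ lie in $(y,y^\kappa]$. Once $\B$, $s$ and the cell are fixed, the variables $d,q,m_2,n_2$ are independent.

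\begin{lm}\label{swap}
We have $\displaystyle\sum_{\B\text{ typical}}\mu(\B)\,\E\big|F_\B(dm_2,qn_2)-F_{\B'}(qm_2,dn_2)\big|^2\ll\eps^2.$
\end{lm}
\begin{proof}
The function $F_{y^\kappa}$ takes the same value at $(r,dm_2,qn_2)$ and at $(r,qm_2,dn_2)$. By \eqref{FB}, it is enough to bound the mean of $|F_y-F_{y^\kappa}|^2$ at each of these two points. In this proof, implied constants may depend on $\eps,K,\kappa$ but not on $\delta$.

A value of $d$ has probability at most $1/d$. Given $d$, a value of $q$ has probability $\ll t'/(q|S_\B|)\ll1/q$. By \eqref{mass}, the tuple $(\B,d,q,m_2,n_2)$ therefore has weight $\ll Z_\B/x$. Since $Z_\B\asymp Z_{\B'}$, this is bounded by a constant times the measure of the fibre over either point. A given point comes from at most $\Omega^{K+2}$ tuples, where $\Omega$ counts the primes of $(y,y^\kappa]$ dividing $mn$. As $\Omega$ has bounded moments, Cauchy--Schwarz and \eqref{stable} bound both means by $O(\delta^{1/2})$. This is at most $\eps^2$ if $\delta$ is small enough.
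\end{proof}

The next lemma turns this symmetry into structure.

\begin{lm}\label{four}
Let $d,q,m,n$ be independent random variables with finite ranges. Let $G_1$ be a convex combination of functions $\varphi(d,m)\psi(q,n)$, and let $G_2$ be a convex combination of functions $\varphi(q,m)\psi(d,n)$, all factors being $1$-bounded. Then there is a partition $\mathcal B$ of the range of $d$ into $O_\eps(1)$ atoms such that
$$\|G_1-\E_{\mathcal B}G_1\|_2\le\|G_1-G_2\|_2+O(\eps),$$
where $\E_{\mathcal B}$ averages $d$ over its atom and fixes the other variables.
\end{lm}
\begin{proof}
By random sampling, $G_1$ is within $\eps$ in $L^2$ of an average $G_0$ of $\eps^{-2}$ of its terms. The energy increment argument for weak regularity \cite{FK} gives a partition $\mathcal B$ with $O_\eps(1)$ atoms such that
$$\big|\E\,(\varphi-\E_{\mathcal B}\varphi)(d,m)g(d)g'(m)\big|\le\eps^2$$
for each sampled $\varphi$ and all $1$-bounded $g,g'$. Put $G'=G_0-\E_{\mathcal B}G_0$. Fixing $q$ and $n$, we see that $|\langle G',G_2\rangle|\le\eps^2$. Hence
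$$\|G'\|_2^2=\langle G',G_0\rangle\le\|G'\|_2\|G_0-G_2\|_2+\eps^2,$$
and the lemma follows.
\end{proof}

\subsection{Conclusion}
For each $\B$, $s$ and cell, apply Lemma \ref{four} to the two functions of Lemma \ref{swap}. Write
$$F_\B(dm_2,n_1)=F^\sharp(d,m_2,n_1)+F^\flat(d,m_2,n_1),$$
where $F^\sharp$ is the average over the atom of $d$. Then $\sum_\B\mu(\B)\E|F^\flat(d,m_2,qn_2)|^2\ll\eps^2$.

We want the same bound with a uniform $n_1\in\I_j$ in place of $qn_2$. Observe that
$$\E_{d,m_2}|F^\flat(d,m_2,n_1)|^2=\sum_{v,v'}c_vc_{v'}\lambda_{v,v'}\beta(vn_1)\overline{\beta(v'n_1)},\qquad|\lambda_{v,v'}|\le4.$$
By \eqref{TK0}, the cost of the replacement is
\begin{equation}\label{cost}
\ll\eps+\sum_{v,v'}c_vc_{v'}\E_q\big|\E_{n_1\in\I_j}(q1_{q\mid n_1}-1)\beta(vn_1)\overline{\beta(v'n_1)}\big|.
\end{equation}
The function of $q$ averaged here depends on $\B$, but not on $s$ or on the cell. Given $s,p_1,\ldots,p_K$, a value of $t'$ confines $\log p_0$ to an interval of length $\eps^2$ on which $\log p_0\asymp\eps^2t'$. This has probability $\ll1/(Gt')$. So, with only $\B$ fixed, each value of $q$ has probability $\ll1/(Gq)$. By \eqref{TK2}, the mean of \eqref{cost} is $O(\eps+G^{-1/2})=O(\eps)$. Thus
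$$\sum_\B\mu(\B)\,\E|F^\flat(d,m_2,n_1)|^2\ll\eps.$$

For fixed $d$, the function $|F^\flat|^2$ is a convex combination of bounded products $\varphi(m_2)\psi(n_1)$. By Lemma \ref{pseudo}, \eqref{params} and regularity, inserting the weight $\nu(drm_2n_1+h)$ changes its mean by $O(\eps)$. Cauchy--Schwarz now shows that $F^\flat$ contributes $O(\eps^{1/2})$ to \eqref{marked}.

It remains to treat $F^\sharp$, which is $1$-bounded and constant in $d$ on each atom. Number the atoms of each partition. There are $L^{o(1)}$ choices for $i,j,s$, the cell and the number of the atom; fix one. The atom may still depend on $r$. Writing $\ell=rm_2n_1$ and using \eqref{mass} with $Z_\B\le\tau(r)$, we bound the contribution by
$$\ll\frac1x\sum_{r\in\R}\ \sum_{\ell\ll x/D,\ r\mid\ell}\tau(\ell)^2\Big|\sum_{d\in\mathcal D}\gamma(d,r)f(d\ell+h)\Big|$$
for some $1$-bounded $\gamma$. Since $\sum_{\ell\ll x/D}\tau(\ell)^5\ll xL^{31}/D$, Cauchy--Schwarz and dilation-uniformity bound this by $O(L^{-4})$. Theorem \ref{transfer} follows.\qed

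\section{Proof of Proposition \ref{typeII}}\label{sec:typeII}
In this section we write $M,N,P$ for $M',N',P_0$. We put $f=a*1_{\mathcal Q}$, which is bounded in terms of $\eta$. Set
$$Q=LYE,\qquad H=P^{1/10},\qquad R=P^\delta,\qquad J=\lfloor L^{1/6}\rfloor,\qquad U=\exp(L^{1/5}).$$
Here $\delta$ is small in terms of $\eta$, and $C_0$ is large in terms of $\delta$. The exponents in $Q^{O(1)}$ and $R^{O(1)}$ are absolute. Let $\mathcal E$ be the set of products $p_1\cdots p_K$ with $p_l\in(P_l,2P_l]$, so that $\sum_{e\in\mathcal E}1/e\le1$.

\subsection{The determinant graph}
Let $v=(b,n)$, where $b\in\Z$ and $n\in(N,2N]$ is prime. We call $v$ \emph{good} if
\begin{equation}\label{good}
j\equiv bk\bmod n,\quad|j|\le H,\quad|k|\le HN/P\qquad\Longrightarrow\qquad j=k=0.
\end{equation}
This forces $n\nmid b$, and it excludes $O(H^2N/P)$ classes $b\bmod n$. Equivalently, every nonzero $\xi\in\Z^2$ has $\|\xi\|_v>H/P$, where
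$$\|\xi\|_v=\max\big(|\det(v,\xi)|/P,\ |\xi_2|/N\big).$$
The fractions $b/n$ attached to distinct good pairs are $1/(4N^2)$-spaced.

A \emph{node} is a triple $\omega=(b,n,p)$ with $(b,n)$ good and $p\in(P,2P]$ prime. It is \emph{real} if $p\mid b$. For coprime $e,e'\in\mathcal E$, a node $\omega'=(b',n',p')$ is an \emph{$(e,e')$-neighbour} of $\omega$ if $p'\ne p$ and
\begin{equation}\label{edge}
e(bn'-hp)=e'(b'n-hp').
\end{equation}
A $y$-smooth $r$ divides $bn'-hp$ if and only if it divides $b'n-hp'$. In that case we say that $r$ divides the edge.

\begin{lm}\label{degrees}
Let $\omega$ be a node.
\begin{enumerate}
\item Given $e,e'$, it has at most one neighbour with each prime $p'$. For $y$-smooth $r\le Y^2$, it has $O(P/(e'r))$ neighbours for which $r$ divides the edge.
\item Given $p'$, there is at most one triple $(e,e',\omega')$ such that $\omega'$ is a real $(e,e')$-neighbour of $\omega$ with prime $p'$.
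\end{enumerate}
\end{lm}
\begin{proof}
(1) Modulo $n$, equation \eqref{edge} determines $n'$ from $p'$, and then $b'$ is determined. The condition $e'r\mid bn'-hp$ leaves at most $|h|$ classes for $n'$ modulo $e'r$. In each class, write $n'=n_0+e'rk$ with $0\le k\le N/(e'r)$. Then $k/n\equiv\theta_0+\theta p'\bmod1$, where $\theta_0$ is fixed, $\theta=-h\,\overline{ebr}/n$, and the bar denotes the inverse modulo $n$. By \eqref{good}, the distance from $j\theta$ to $\Z$ is at least $H/(2Per)$ for $1\le j\le e'r$. The Erd\H os--Tur\'an inequality bounds the number of $p'$ by $O(P/(e'r)+Per(\log Q)/H)$, and the first term dominates.

(2) Take two such triples, indexed by $1$ and $2$. Modulo $p'$, equation \eqref{edge} gives $bn_i'\equiv hp\not\equiv0$. Hence $n_1'-n_2'=p'k$ with $|k|\le N/P$. Modulo $n$ it now gives
$$e_1e_2bk\equiv-h(e_1'e_2-e_2'e_1).$$
By \eqref{good} we have $e_1'e_2=e_2'e_1$. Coprimality and (1) show that the two triples coincide.
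\end{proof}

Expand the square in $T(f)$. Write $d=pe$, $d'=p'e'$, $d'\ell+h=mn'$ and $d\ell+h=m'n$. The terms with $(d,d')>1$ contribute $O(XDL/y)$. The terms where $\ell$ has more than $L^{110}$ divisors in $\R$ contribute $O(XDL^{-107})$.

For coprime $d,d'$, the existence of $\ell$ is equivalent to \eqref{edge} with $b=pm$ and $b'=p'm'$. Given $d,d',n$ and $m\bmod n$, this equation determines $n'$, and it then restricts $m$ to one class modulo $p'$. So the number of terms in which one of the two pairs is not good is
$$\ll D^2\cdot N\cdot\frac{H^2N}P\cdot\frac M{NP}\ll XE^2H^2.$$
These are negligible too. Let $T'$ be the sum of the remaining terms.

We now lift the graph as in \cite{PD}; the construction is that of Kikuchi matrices \cite{WAM}. Let $\U$ be the set of squarefree integers made of exactly $J$ primes from each of the intervals $(P_l,2P_l]$, $1\le l\le K$. A \emph{vertex} is a pair $\zeta=(\omega,u)$ with $\omega$ a node and $u\in\U$. Join $(\omega,u)$ to $(\omega',u')$ if $e=u/(u,u')$ and $e'=u'/(u,u')$ lie in $\mathcal E$ and $\omega'$ is an $(e,e')$-neighbour of $\omega$. Give this edge the weight
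\begin{equation}\label{weight}
\mathcal A(\zeta',\zeta)=\sum_{r\in\R,\ r\mid bn'-hp}\overline{\gamma(pe,r)}\,\gamma(p'e',r)
\end{equation}
if the sum has at most $L^{110}$ terms, and the weight $0$ otherwise. Put $\Phi(\zeta)=a(b/p)1_{\mathcal Q}(n)$ on real vertices, and $\Phi=0$ elsewhere.

Let $\pi_l$ be the number of primes in $(P_l,2P_l]$. Each term of $T'$ lifts to $\prod_l\binom{\pi_l-2}{J-1}\ge|\U|J^K/E$ edges. Put $\mathcal N=XP|\U|$, so that $\|\Phi\|_2^2\ll\mathcal N$. By Cauchy--Schwarz, Proposition \ref{typeII} will follow from
\begin{equation}\label{goal}
\sum_{\zeta'}1_{p'\mid b'}|\mathcal A\Phi(\zeta')|^2\ll\mathcal NJ^{2K}L^{-100}.
\end{equation}

\subsection{Removal of a divisibility condition}
The next lemma is used twice. In it, $\U$ may be any set of integers in $[1,U]$ whose prime factors lie in $(y,P]$, and $u^*$ is another such integer. The \emph{slope} of a vertex $\zeta=(b,n,p,u)$ is $ub/n$. For $s\in u\Z$, the \emph{translate} $\zeta+s=(b+sn/u,n,p,u)$ is again a vertex.

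\begin{lm}\label{sampling}
Let $\Delta,\lambda>0$ with $1/P\le\lambda/\Delta\le1/L$. Let $\K(\zeta',\zeta)=\K_0(\zeta',\zeta)\Gamma(\zeta',\zeta)$ be a matrix indexed by vertices, where $\Gamma$ is $1$-bounded and depends on $b,b'$ only through $\{r\in\R:r\mid bn'-hp\}$. Suppose that $\K_0$ and its transpose satisfy the following.
\begin{enumerate}
\item $\K_0(\zeta',\zeta)=0$ unless the slopes differ by at most $U/N^2$.
\item $\K_0(\zeta'+s,\zeta+s)=\K_0(\zeta',\zeta)$ for $s\in uu'u^*\Z$.
\item $\sum_{\zeta'}|\K_0(\zeta',\zeta)|\le\Delta P$ for every $\zeta$.
\item $\sum_{\zeta':\,p'=q}|\K_0(\zeta',\zeta)|(1_{p'\mid b'}+1/P)\le\lambda$ for every $\zeta$ and every prime $q$.
\end{enumerate}
Then, for any bounded $\Phi$ supported on real vertices with $0<b\le4PM$,
$$\sum_{\zeta'}\Big(1_{p'\mid b'}-\frac1{p'}\Big)|\K\Phi(\zeta')|^2\ll\Delta^{3/2}\lambda^{1/2}L\,\mathcal N.$$
\end{lm}
\begin{proof}
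The left-hand side is $\langle\mathcal Z\Phi,\Phi\rangle$ for a Hermitian matrix $\mathcal Z$ indexed by the real vertices with $0<b\le4PM$. Let $k$ be the least even integer above $L^{1/5}$. By (1) and the spacing of fractions, $\mathcal Z^k$ has at most $XU^{O(1)}$ nonzero entries. Jensen's inequality and Cauchy--Schwarz give
$$|\langle\mathcal Z\Phi,\Phi\rangle|^k\le\|\Phi\|_2^{2k-2}\langle\mathcal Z^k\Phi,\Phi\rangle\le O(\mathcal N)^{k-1}\big(XU^{O(1)}\tr\mathcal Z^{2k}\big)^{1/2}.$$
Since $U^{1/k}\ll1$, it suffices to prove that
\begin{equation}\label{trace}
\tr\mathcal Z^{2k}\le XU^{2}\,O(\Delta^3\lambda k)^k.
\end{equation}

The trace is a sum over closed walks $\zeta_1,\ldots,\zeta_{4k}$. An odd position carries the factor $1_{p_i\mid b_i}1_{0<b_i\le4PM}$, and an even one carries $1_{p_i\mid b_i}-1/p_i$. We group the walks into families, a family consisting of the translates of one walk by $tu^*\prod_iu_i$, $t\in\Z$. Along a family the entries of $\K_0$ are constant, and $p_i\mid b_i$ holds on exactly one class of $t$ modulo $p_i$. The condition $0<b_1\le4PM$ confines $t$ to an interval $I$ of length at least $x^\eta$, and the other size conditions confine it to a subinterval.

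\medskip\noindent\textbf{Families in which the prime at some even position occurs only once.}
Let $\Psi(t)$ be the product of the factors $\Gamma$ and $\overline\Gamma$. It is determined by which prime powers in $\R$ divide each of $4k$ linear forms in $t$, whose leading coefficients are $y$-rough. Call a prime $q\le y$ \emph{active} if it divides one of these forms. This happens on at most $4k$ classes modulo $q$.

By inclusion--exclusion, $\Psi=\sum_S\Psi_S$, where $S$ ranges over sets of primes up to $y$. Here $|\Psi_S|\le2^{|S|}$, the function $\Psi_S$ vanishes unless all primes of $S$ are active, and it has a $y$-smooth period at most $Y^{|S|}$. Keep only the sets with $|S|<s:=\lceil\sqrt L\rceil$. If $A(t)$ is the number of active primes, the error is $O(3^s\binom{A(t)}s)$. Its mean on $I$ is
$$\ll\frac1{s!}\Big(12k\sum_{q\le y}\frac1q\Big)^s+x^{-\eta/2}\ll\exp(-\sqrt L).$$
Each retained term, multiplied by the divisibility factors, has period $x^{o(1)}$. It has mean zero, because of the prime occurring once. There are $x^{o(1)}$ such terms. So the family contributes $\ll|I|\exp(-\sqrt L)\prod|\K_0|$.

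Any vertex can be made real by a translation, so (2) and (4) imply $|\K_0|\le\lambda$. There are at most $XU^2$ vertices with $0<b\le4PM$. By (3), these families contribute $\ll XU^2(\Delta P)^{4k}\exp(-\sqrt L)$ in total. This is acceptable in \eqref{trace}.

\medskip\noindent\textbf{The other families.}
Call a position \emph{old} if its prime occurs earlier in the walk, and \emph{new} otherwise. At least $2k$ positions carry repeated primes, so at least $k$ are old. Bound the factor at position $i$ by $w_i=1_{p_i\mid b_i}+1/p_i$. The product of the $w_i$ has period $x^{o(1)}$, so its mean on $I$ is at most twice its complete mean. The complete mean can also be computed by translating by $tu^*\prod_{u\in\U}u$, with $t$ uniform modulo the product of all primes in $(P,2P]$.

Fix $\zeta_1$ and the set of old positions, and bound the closing edge by $\lambda$. We sum over $\zeta_{4k},\ldots,\zeta_2$, in this order. At a new position, the earlier weights are independent of $t\bmod p_i$, and $w_i$ has mean $2/p_i$. By (3), this step costs at most $2\Delta$. At an old position there are at most $4k$ choices for $p_i$. By (2) and (4), this step costs at most $4k\lambda\le2\Delta$, for every $t$. The total is $\ll XU^22^{4k}(2\Delta)^{3k}(4k\lambda)^k$, which proves \eqref{trace}.
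\end{proof}

We apply Lemma \ref{sampling} to $\K=L^{-110}\mathcal A$, with $\K_0$ the adjacency matrix and $u^*=1$. Each $u\in\U$ has $J^K$ divisors in $\mathcal E$, so Lemma \ref{degrees} allows $\Delta\asymp J^K$ and $\lambda=2$. Replacing $1_{p'\mid b'}$ by $1/p'$ in \eqref{goal} therefore costs $O(L^{221}J^{3K/2}\mathcal N)$. This is acceptable because $K=4000$.

Next, we expand $\sum_{\zeta'}|\mathcal A\Phi(\zeta')|^2/p'$ as a sum over paths $\zeta_1,\zeta',\zeta_2$ with real endpoints. If $p_1=p_2$, then $\zeta_1=\zeta_2$ by Lemma \ref{degrees}(2). Such paths contribute $O(L^{220}J^K\mathcal N)$.

If $p_1\ne p_2$, the two endpoints are real for a proportion $O(P^{-2})$ of the translates of the path. This remains true if we only translate by multiples of a given $y$-smooth number of size $L^{O(1)}$. Let $\tau_1,\tau_2$ be the numbers of $r\in\R$ dividing the two edges. Using $\tau_1\tau_21_{\tau_1>L^{110}}\le L^{-110}\tau_1^2\tau_2$ and Lemma \ref{degrees}(1), we remove the truncation in \eqref{weight} at the cost
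$$\ll L^{-110}J^{2K}\mathcal N\sum_{r_1,r_2,r_3\le Y}\frac1{[r_1,r_2]r_3}\ll L^{-100}J^{2K}\mathcal N.$$

Now fix $u'$, the pairs $(e_i,e_i')$ of the two edges, the integers $r_i$ in \eqref{weight}, and the classes of $m_i=b_i/p_i$ modulo $r_i$. There are $|\U|Q^{O(1)}$ choices. The condition that $r_i$ divides the edge then depends only on $n'$. To express that $p',p_1,p_2$ are distinct, we average over random partitions of the primes into three sets $\mathcal S_0,\mathcal S_1,\mathcal S_2$. Since $R$ exceeds any required power of $Q$, the bound \eqref{goal} follows from the next lemma.

\begin{lm}\label{dense}
For $i=1,2$, let $\T_i(\omega',\omega)$ indicate that $\omega'$ is an $(e_i,e_i')$-neighbour of $\omega$. Let $\Phi_i$ be supported on real nodes, with
$$\Phi_i(pm,n,p)=c_i(p)a(m)1_{m\equiv a_i\bmod r_i}1_{\mathcal Q}(n),$$
where $r_i\le Y$ and $c_i$ is $1$-bounded and supported on $\mathcal S_i$. Let $g(n',p')$ be $1$-bounded and supported on $p'\in\mathcal S_0$. Then
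$$\langle g\T_1\Phi_1,\T_2\Phi_2\rangle\ll XP^2Q^{O(1)}R^{-1/2}.$$
\end{lm}

\subsection{Proof of Lemma \ref{dense}}
Counting paths by translation, as above, gives
\begin{equation}\label{T1}
\|\T_1\Phi_1\|_2^2\ll XP^2.
\end{equation}
Write $(e,e')=(e_2,e_2')$ and $[v,v']=ebn'-e'b'n$. Equation \eqref{edge} says that $[v,v']=h(ep-e'p')$. Let $\psi(\xi)=\max(0,\min(1,2-|\xi|))$, and put
$$A_\theta(v',v)=\psi\Big(\frac{[v,v']}{PQ}\Big)\ex(\theta[v,v']),\qquad\T_{\mathfrak B}(\omega',\omega)=\int_{\mathfrak B}A_\theta(v',v)\,\ex\big(\theta h(e'p'-ep)\big)\,d\theta.$$
Let $\mathfrak M$ be the set of $\theta\bmod1$ within $R/P$ of a rational of denominator at most $R$, and let $\mathfrak m$ be its complement. Then $|\mathfrak M|\le2R^3/P$, and $\T_2=\T_{\mathfrak M}+\T_{\mathfrak m}$ whenever $p\ne p'$. For a function $\Psi$ on nodes, put $\widehat\Psi_\theta(v)=\sum_p\Psi(v,p)\ex(-\theta hep)$. Bessel's inequality gives
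\begin{equation}\label{bessel}
\|\T_{\mathfrak B}\Psi\|_2^2\le\int_{\mathfrak B}\|A_\theta\widehat\Psi_\theta\|_2^2\,d\theta,\qquad\int_0^1\|\widehat\Psi_\theta\|_2^2\,d\theta=\|\Psi\|_2^2.
\end{equation}

\medskip\noindent\textbf{Claim 1.} The operator norm of $\T_{\mathfrak m}$ is $\ll PQ^{O(1)}R^{-1/2}$.
\begin{proof}
By \eqref{bessel}, it suffices to bound the absolute row sums of $A_\theta^*A_\theta$ for $\theta\in\mathfrak m$. We may first enlarge the range of $v'$ to all integer points with $N<n'\le2N$. Put $\tilde v=(e'b',en')$, so that $[v,v']=\det(v,\tilde v)$.

Fix a good pair $v_1$. In the entry indexed by $(v_1,v_2)$, only terms with $\|\tilde v\|_{v_1}\ll Q$ and $\|v_2-v_1\|_{v_1}\ll Q$ occur. Let $\xi$ be a shortest nonzero integer vector for this norm, of length $1/S$. Minkowski's theorem and goodness give $\sqrt P\ll S\le P/H$. A ball of radius $O(Q)$ meets $O(QP/S)$ lattice lines parallel to $\xi$, each in $O(QS)$ points. Summing over $\tilde v$ along progressions of step $ee'\xi$, we bound the row sum by
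$$Q^{O(1)}P\sum_{|j|\ll Q^3P/S}\min\big(S,\ \mathrm{dist}(j\theta,\Z)^{-1}\big).$$
By Dirichlet's theorem, $\theta$ is within $q^{-2}$ of a reduced fraction of denominator $q\in(R,P/R]$. The sum over $j$ is thus $\ll(Q^3P/(Sq)+1)(S+q\log q)\ll Q^4P/R$.
\end{proof}

\noindent\textbf{Claim 2.} We have $\|\T_{\mathfrak M}\Phi_2\|_2^2\ll XP^2Q^{O(1)}/R$.
\begin{proof}
By \eqref{bessel}, it suffices to show that $\|A_\theta(\widehat{\Phi_2})_\theta\|_2^2\ll XP^3Q^{O(1)}R^{-4}$ whenever $\theta$ is within $R/P$ of a fraction of denominator $q\le R$. There are $O(XPQ)$ relevant good pairs $v'$, and each sees at most $PQ^{O(1)}$ triples $(p,m,n)$.

Put $T=XR^3$. Split $p,m,n$ into classes modulo $q$, split $n$ into intervals of relative length $R^{-3}$, and split $\log(pm/n)$ into intervals of length $1/T$. For fixed $v'$, the kernel $A_\theta$ is constant up to $O(Q/R^2)$ on each piece, and this error is acceptable. Each $v'$ sees $R^{O(1)}$ pieces, and each piece is seen by at most $PQ^{O(1)}$ pairs $v'$. Let $\delta_1=\eta/50$. As $\delta$ is small, it is enough to show the following for fixed classes and a fixed interval for $n$, on average over the position of the partition of $\log(pm/n)$:
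\begin{equation}\label{short}
\sum_{I}\Big|\sum_{\log(pm/n)\in I}c(p)a(m)1_{\mathcal Q}(n)\Big|^2\ll XP^{2-\delta_1}.
\end{equation}
Here $c$ is $1$-bounded, and $m$ lies in a class to a modulus at most $RY$.

We may reinstate the triples for which $(pm,n)$ is not good. Those with $n\nmid m$ number $O(XH^2)$, with $O(P)$ in each $I$, so they cost $O(XH^2P)$. For those with $n\mid m$, the ratio $pm/n$ is one of $O(PM/N)$ integers. These lie in distinct intervals $I$, and each arises $O(NL)$ times, so they cost $O(XPL^2)$.

By Gallagher's lemma, the average of the left-hand side of \eqref{short} is now
$$\ll\frac1T\int_{-T}^T|C(t)A(t)B(t)|^2dt,$$
where $C(t)=\sum c(p)p^{it}$, $A(t)=\sum a(m)m^{it}$ and $B(t)=\sum n^{it}$, over the ranges just described. We have used $|B(-t)|=|B(t)|$. We conclude as Matom\"aki and Radziwi{\l}{\l} do in \cite{MR}. By the mean value theorem for $AB$, the $t$ with $|C(t)|\le P^{1-\delta_1}$ contribute $O(XP^{2-2\delta_1})$.

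Let $\mathcal S$ be a $1$-spaced set of the other $t$. The mean value theorem for $C^j$, with $j=\lceil\log T/\log P\rceil$, gives $|\mathcal S|\ll L2^jj!P^{2\delta_1j}\ll X^{\eta/3}$. As $M\ge X^{1/2+\eta/2}$, inequality \eqref{HM} yields $\sum_{t\in\mathcal S}|A(t)|^2\ll M^2L$. Recall that $P\le L^C$. By \eqref{VK}, there is $A'$ such that $B(t)\ll N/(PL)$ for $|t|\ge L^{A'}$. For $|t|<L^{A'}$, partial summation and \eqref{SW} give $A(t)\ll M/(PL^{A'})$. Both ranges contribute $O(X)$.
\end{proof}

By \eqref{T1} and Claim 2, the contribution of $\T_{\mathfrak M}$ to Lemma \ref{dense} is acceptable. That of $\T_{\mathfrak m}$ is $P\langle\K\Phi_1,\Phi_2\rangle$, where $\K$ is the matrix $P^{-1}\T_{\mathfrak m}^*\,g\,\T_1$, restricted to columns with prime in $\mathcal S_1$ and rows with prime in $\mathcal S_2$.

We check that Lemma \ref{sampling} applies to $\K$, with $\Gamma=1$. Label the columns with $u=e_1e_2'$ and the rows with $u=e_2e_1'$, and put $u^*=e_1'e_2'$. Conditions (1) and (2) hold, as one sees by giving the intermediate node the label $u^*$. On the relevant entries,
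$$|\T_{\mathfrak m}|\le\T_2+\frac{2R^3}P1_{|[v,v']|\le2PQ},$$
so (3) holds with $\Delta=R^3Q^{O(1)}$.

For (4), eliminate $p'$ between two instances of \eqref{edge}. A common neighbour of $\omega_1$ and $\omega_2$ satisfies
$$(e_1e_2'b_1-e_2e_1'b_2)n'-e_1'e_2'(n_1-n_2)b'=h(e_1e_2'p_1-e_2e_1'p_2).$$
The right-hand side is nonzero because $p_1\neq p_2$. So the points $(e_1'b',e_1n')$ lie on a line. They also lie in a ball of radius $O(Q)$ for $\|\cdot\|_{v_1}$, so by goodness there are $O(QP/H)$ of them. Hence every entry of $\K$ is $O(Q/H)$. By the spacing of fractions, in a given row or column there are at most $PQ^{O(1)}$ nonzero entries with a given prime, and at most $Q^{O(1)}$ of them belong to real nodes. Thus (4) holds with $\lambda=Q^{O(1)}/H$.

Since $\Delta^{3/2}\lambda^{1/2}L\le1/R$, Lemma \ref{sampling}, Claim 1 and \eqref{T1} give
$$|\langle\K\Phi_1,\Phi_2\rangle|^2\ll XP\Big(\frac1P\|\K\Phi_1\|_2^2+\frac{XP}R\Big)\ll\frac{X^2P^2Q^{O(1)}}R.$$
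This proves Lemma \ref{dense}, and with it Proposition \ref{typeII}.\qed

\appendix
\section{Pseudorandomness of the majorant}
\begin{lm}\label{pseudo}
Let $w\ge2|h|$ be fixed and let $w\le z\le x^{c/100}$. Take two intervals of length at least $x^{c/2}$. Let $\I,\I'$ consist either of one residue class modulo $\prod_{p\le w}p$ in each interval, or of the $y$-rough integers in each, where $1\le y\le z$. Let $g\ge1$ be an integer with $\sigma:=\sum_{p\mid g,\,p>w}1/p\le1$. Then, for $1$-bounded $\varphi,\psi$ and large $x$,
$$\big|\E_{m\in\I}\E_{n\in\I'}\varphi(m)\psi(n)(\nu_{w,z}(gmn+h)-1)\big|^4\ll\frac1w+\sigma+\exp\Big(-\frac{cL}{100\log z}\Big).$$
In the second case we also have, for every integer $g\ge1$,
\begin{equation}\label{upper}
\E_{n\in\I'}\nu_{w,z}(gn+h)\ll\prod_{p\mid g,\ p>w}\Big(1+\frac1p\Big).
\end{equation}
\end{lm}
\begin{proof}
Two applications of Cauchy--Schwarz bound the fourth power by
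$$\E_{m_1,m_2\in\I}\E_{n_1,n_2\in\I'}\prod_{i,j}\big(\nu_{w,z}(gm_in_j+h)-1\big).$$
Expand the product. Each term is a sifting problem of bounded dimension, to which we apply the fundamental lemma with level $x^{c/100}$. Its main term is a product of local factors over $w<p\le z$. For $p\nmid g$, each form vanishes modulo $p$ with probability $1/p+O(p^{-2})$, and any two vanish together with probability $O(p^{-2})$. This holds whether or not the variables are restricted to units, so the local factor is $1+O(p^{-2})$. For $p\mid g$ it is $1+O(1/p)$. Hence every term equals $1$ up to the stated error, and the main terms cancel. The bound \eqref{upper} is the same computation for a single linear form.
\end{proof}

\section{Concentration of divisors}
The argument below follows Maier and Tenenbaum \cite{MT}.
\begin{lm}\label{divisors}
Let $y\ge3$, and let $r$ be a random $y$-smooth integer, with probability proportional to $\tau(r)/r$. For every $\eps'>0$, with probability at least $1-\eps'$,
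$$\int_{-1}^1\Big|\sum_{u\mid r}u^{it}\Big|^2dt\ll_{\eps'}\frac{\tau(r)^2}{\log y}.$$
\end{lm}
\begin{proof}
The events $p\,\|\,r$ are independent, with probabilities $\kappa_p=2/p+O(p^{-2})$. For integers $0\le j\le\log\log y$, let $\mathcal P_j$ be the set of primes with $e^{-j}\log y<\log p\le\log y$, and let $\omega_j$ count the $p\in\mathcal P_j$ with $p\,\|\,r$. We have $\E(7/8)^{\omega_j}\ll e^{-j/4}$ and $\frac74\log\frac87<\frac14$. So, for a suitable $C=C(\eps')$, the event $\mathcal G$ that $\omega_j\ge7j/4-C$ for all $j$ has probability at least $1-\eps'/2$.

Suppose that $|t|\le1$ and $e^j\le|t|\log y\le e^{j+1}$. On $\mathcal G$,
$$\frac1{\tau(r)^2}\Big|\sum_{u\mid r}u^{it}\Big|^2\le\prod_{p\in\mathcal P_j,\ p\|r}\frac{1+\cos(t\log p)}2\le2^{C-7j/4}\prod_{p\in\mathcal P_j,\ p\|r}\big(1+\cos(t\log p)\big).$$
The last product has mean $\prod_{p\in\mathcal P_j}(1+\kappa_p\cos(t\log p))$, which is $O(1)$ by the prime number theorem. We bound the range $|t|\le1/\log y$ trivially. The integral divided by $\tau(r)^2$, restricted to $\mathcal G$, therefore has mean
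$$\ll\frac{2^C}{\log y}\sum_{j\ge0}e^j2^{-7j/4}\ll\frac{2^C}{\log y},$$
since $2^{7/4}>e$. Markov's inequality completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bie} P.-Y. Bienvenu, \emph{Asymptotics for some polynomial patterns in the primes}, arXiv preprint, 2015.
\bibitem{FK} A. Frieze and R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica 19 (1999), 175--220.
\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.
\bibitem{HR} H. A. Helfgott and M. Radziwi{\l}{\l}, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.
\bibitem{HLWW} G. Hu, G. L\"u, Z. Wang and J. Wu, \emph{On the higher-order Titchmarsh divisor problem}, arXiv:2611.12756.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986), 223--225.
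\bibitem{LWW} G. L\"u, Z. Wang and J. Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242.
\bibitem{MT} H. Maier and G. Tenenbaum, \emph{On the set of divisors of an integer}, Invent. Math. 76 (1984), 121--128.
\bibitem{Mat} K. Matom\"aki, \emph{On the greatest prime factor of $ab+1$}, Acta Math. Hungar. 124 (2009), 115--123.
\bibitem{MR} K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.
\bibitem{Mon} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, Amer. Math. Soc., 1994.
\bibitem{PD} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, September 2026, github.com/openai/math.
\bibitem{WD} OpenAI, \emph{Weighted dilation graphs, smooth shifted primes and totient fibers}, preprint, September 2026, github.com/openai/math.
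\bibitem{Pil} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.
\bibitem{SS} A. S\'ark\"ozy and C. L. Stewart, \emph{On prime factors of integers of the form $ab+1$}, Publ. Math. Debrecen 56 (2000), 559--573.
\bibitem{WAM} A. S. Wein, A. El Alaoui and C. Moore, \emph{The Kikuchi hierarchy and tensor PCA}, Proceedings of FOCS 2019.
\bibitem{TP} \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.
\end{thebibliography}
\end{document}
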